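\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\proc}[1]{\textnormal{\scshape#1}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\fil}{\operatorname{fill}}

\begin{document}

\title{Maximum Flow with Arbitrary Capacities and Terminals in Planar and Bounded-Genus Graphs in Polylogarithmic Parallel Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that polynomially many processors can deterministically find, in $O(\log^4 n)$ time, a maximum flow between any sets of sources and sinks in an $n$-node directed planar graph with arbitrary capacities. The same holds for graphs of bounded genus with a bounded number of apices. The problem is therefore in NC when capacities are written in binary, the setting in which it is P-complete for general graphs. Earlier NC algorithms restricted either the capacities or the terminals.
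\end{abstract}

\section{Introduction}

In a maximum flow problem, one ships a commodity from the sources of a directed graph to its sinks, in as large a quantity as the arc capacities allow. This paper asks whether the problem is in NC for planar graphs, that is, whether polynomially many processors can solve it in polylogarithmic time.

In general graphs the answer depends on the size of the capacities. In 1982, Goldschlager, Shaw and Staples~\cite{GSS82} proved the problem P-complete for capacities written in binary. For polynomially bounded integer capacities it reduces to bipartite matching, which is in randomized NC~\cite{KUW86} and, by a recent result of Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT26}, in NC. Scaling handles larger capacities, but needs one stage for every bit~\cite{OS93}. The best time bound that is independent of the capacities is near-linear in the number of arcs~\cite{Orlin93,KP26}.

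For planar graphs, Johnson~\cite{Johnson87} gave an NC algorithm for one source and one sink. Miller and Naor~\cite{MN95} gave NC algorithms for two further cases: the amount supplied or consumed at each terminal is prescribed, or the terminals lie on a bounded number of faces. They left open the case of arbitrary terminals. Sankowski~\cite{Sankowski18} solved that case for polynomially bounded integer capacities, by a reduction to weighted perfect matching.

To our knowledge, the problem with arbitrary terminals and arbitrary capacities has remained open, even for a single sink. The matching algorithms are algebraic, and their work grows with the numerical values of the capacities. The near-linear sequential algorithm of Borradaile, Klein, Mozes, Nussbaum and Wulff-Nilsen~\cite{BKMNW} accepts any capacities, but it treats the $O(\sqrt n)$ nodes of a separator one after another.

\paragraph{Our Result}
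We solve the problem in a class that is larger than the planar graphs, which are the case $g=k=0$ below.

\begin{theorem}\label{thm:main}
Fix $g$ and $k$. Let $G$ be an $n$-node directed graph with non-negative real capacities that has Euler genus at most $g$ after the deletion of some $k$ nodes. For any disjoint sets of sources and sinks, a deterministic CRCW PRAM with $n^{O(1)}$ processors finds a maximum flow and a minimum cut in $O(\log^4 n)$ time.
\end{theorem}

An arithmetic operation counts as one step. Capacities are only added, subtracted and compared, except that for $g>0$ a last step multiplies by rationals of $O(\log n)$ bits. If the capacities are $L$-bit integers, all numbers have $L+O(\log^2 n)$ bits, so the problem is in NC. The number of processors is a large polynomial whose degree depends on $g$ and $k$. We do not claim that the algorithm is work-efficient.

\paragraph{Application to binary labeling}
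Finding a most probable binary image under a smoothness prior is a minimum cut problem in which every pixel may be a terminal~\cite{GPS89}. The same is true of finding a ground state of a ferromagnetic Ising model in an arbitrary external field. Our result puts both problems in NC on planar and toroidal grids, for weights of any precision.

\paragraph{Application to monotone circuits}
Circuits of AND and OR gates can be evaluated in NC when they are planar~\cite{Yang91,DK95}, toroidal~\cite{LMS09}, or of bounded genus with their inputs on few faces~\cite{DG22}. Our result evaluates in NC every bounded-genus circuit of monotone \emph{threshold} gates, with unbounded fan-in, weights in binary, and inputs anywhere. The reduction is in Appendix~\ref{apn:circuits}.

\paragraph{Techniques}
We start from the central idea of Borradaile et al.~\cite{BKMNW}, which has an antecedent in~\cite{JV82}. They let a separator act as one node that can absorb or emit any amount of flow, and solve the two sides independently. Then they release the nodes of the separator one at a time. A released node either passes its excess on to the rest of the separator, or is enclosed by a saturated cut. We use only the first such cut, which can be found in parallel. To make up for this, we apply the idea simultaneously to polynomially many overlapping pieces of the graph, chosen by dynamic programming.

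Several other ingredients are borrowed. Fixing labels by solving a region under its least favorable boundary condition is known as partial optimality~\cite{Kovtun03}. Klein and Mozes~\cite{KM11} replace an oversaturated set by a supernode whose cut is exactly saturated. Dynamic programs that assemble a region from pieces without checking for overlap are used for geometric enclosure problems~\cite{AKM93,BCFLR25}. Measuring parallel progress by the size of the smallest remaining obstruction appears in~\cite{KS21,KPS25}. We also use parallel evaluation of low-degree circuits~\cite{VSBR83,MRK88}, tree--cotree decompositions~\cite{Eppstein03}, and the description of flows by dual shortest paths~\cite{MN95,CEN12}.

\subsection{Preliminaries}\label{sec:prel}

Each edge consists of two opposite \emph{darts}. Each dart $d$ has a capacity $c(d)\ge0$, and each node $v$ has a \emph{supply} $b(v)$ of either sign. For a node set $X$, let $\out(X)$ and $\inn(X)$ be the total capacities of the darts leaving and entering $X$, and put
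\[
f^+(X)=\out(X)-b(X),\qquad f^-(X)=\inn(X)+b(X).
\]
The set $X$ is \emph{violated} if $f^+(X)<0$ or $f^-(X)<0$. It is \emph{clean} if none of its subsets is violated. Reversing all darts and negating $b$ exchanges the two signs, so we often argue only for the sign $+$. If $T$ and $Z$ are disjoint, and $w(T,Z)$ is the total capacity of the darts between them in both directions, then
\begin{equation}\label{eq:marginal}
f^+(T\cup Z)-f^+(T)=f^+(Z)-w(T,Z).
\end{equation}
In particular, $f^+$ is submodular, and is additive over the components of a set.

A \emph{labeling} gives each node a sign. If $S$ is the set of nodes labeled $+$, its \emph{cost} is $\out(S)-b(S)$. A node is \emph{forced} to $\sigma$ if it has the label $\sigma$ in every labeling of minimum cost.

\paragraph{Complexes}
We work with graphs assembled from rows of a grid. A \emph{complex} $P$ consists of disjoint paths called \emph{runs}, whose nodes are called \emph{cells}. Every cell has four outgoing darts, named left, right, up and down. The left and right darts join consecutive cells of a run. A \emph{port} is the sequence of up darts, or of down darts, of a subpath of a run. A \emph{seam} joins two equally long ports on different runs, by pairing their darts into edges in the same or in the opposite order. No dart is in two seams.

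A dart that does not lead to a cell in one of these ways is \emph{loose}. Loose darts lead to one extra node, the \emph{ground}, which has supply zero and a prescribed label. Note that every run has a loose dart at each end. All sets below are sets of cells, and connectivity is understood without the ground. The \emph{run graph} is the multigraph whose nodes are the runs and whose edges are the seams. We write $\beta(P)$ for the dimension of its cycle space. A rectangular grid has $\beta=0$.

A set $X$ induces a complex $P[X]$. Its runs are the maximal subpaths of runs inside $X$. The edges of one seam of $P$ between two such subpaths form a seam of $P[X]$. Darts that leave $X$ become loose, and all capacities are kept.

A \emph{hole} of $X$ is a component of $P\setminus X$ that has no loose dart of $P$. If $Z$ is a hole of $X$, all darts leaving $Z$ enter $X$, and so
\begin{equation}\label{eq:hole}
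f^+(X)=f^+(X\cup Z)+f^-(Z).
\end{equation}
The union of $X$ and its holes is $\fil(X)$. A nonempty set is \emph{solid} if it is connected and has no holes. The fills of two disjoint connected sets are nested or disjoint (Lemma~\ref{lem:fill}).

\paragraph{Patches}
A \emph{patch over $P$} is a complex $H$ together with a map to $P$ that sends each run isomorphically onto a subpath of a run, preserves the names of darts, and sends each seam into a seam. Supplies and capacities, including those of the reverses of loose darts, are copied from $P$. A cell of $P$ may have many \emph{copies} in $H$, so a patch is a region that may overlap itself. Every $P[X]$ is a patch, and a patch over a patch over $P$ is a patch over $P$. We also write $H$ for the set of all cells of $H$; this defines $f^\sigma(H)$ and violated patches. A patch \emph{avoids} a set if it has no copy of a cell of that set.

For a nonempty connected set $Q$, a \emph{$Q$-patch} is a connected patch with exactly one copy of each cell of $Q$, in which all edges inside $Q$ are present. We identify these copies with $Q$.

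\paragraph{Reduction to complexes}
Appendices~\ref{apn:draw} and~\ref{apn:flow} reduce Theorem~\ref{thm:main} to a constant number of parallel batches of labeling problems on complexes with at most $N=n^{O(1)}$ cells and $\beta\le\beta_0$, where $\beta_0=3g$. We fix $N$ and $\beta_0$ from now on. All running times are for $N^{O(\beta_0+1)}$ processors.

\subsection{Overview of the algorithm}

If no set is violated, it is optimal to give every cell the label of the ground. Otherwise, a minimal violated set is forced, and one can fix its labels and simplify the instance. There are two obstacles to doing this in parallel. The violations may be of very different magnitudes, so that an optimization procedure sees only the largest. Also, fixing one set may create a new violation, and start a long chain reaction.

To overcome the first obstacle, we build a forced set $F$ that meets \emph{every} violated patch of small cycle rank (Section~\ref{sec:hit}). Suppose that $F$ already meets all violated tree-like patches of at most $s$ cells. A violated tree-like patch of $2s$ cells has a run $K$ that separates it into branches of at most $s$ cells. We do not know this patch. However, for every possible $K$ we can find the cheapest patch that avoids $F$ and has such branches around $K$. The branches are clean, so releasing the cells of $K$ one at a time uncovers a forced set that contains a cell of $K$. That cell also lies in the unknown patch.

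To overcome the second obstacle, we extend each component of $F$ optimally, as far as this can be done without involving another component (Section~\ref{sec:extend}). After the instance is simplified, a violated solid set must contain two disjoint violated solid sets of the old instance. The size of the smallest one therefore doubles, and $O(\log N)$ levels of recursion suffice.

\section{The Algorithm}\label{sec:algo}

The recursive procedure \proc{Label} computes an optimal labeling. It receives a set $\Lambda$ of cells whose labels are wanted, which at the top level contains all cells. It first calls the following procedure, described in Section~\ref{sec:hit}.

\begin{quote}
\proc{HitViolatedPatches}$(P)$\\
{\bf Input:} a complex $P$ with at most $N$ cells and $\beta(P)\le\beta_0$.\\
{\bf Output:} sets $F^+$ and $F^-$, with union $F$, such that
{\it (i)} the cells of $F^\sigma$ are forced to $\sigma$,
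{\it (ii)} each component of $F^\sigma$ contains a violated set, and
{\it (iii)} no violated connected patch with at most $N$ cells and $\beta\le\beta_0+1$ avoids $F$.\\
{\bf Running Time:} $O(\log^3N)$.
\end{quote}

We call the components of $F^+$ and of $F^-$ \emph{seeds}. Each seed is passed to a second procedure, described in Section~\ref{sec:extend}.

\begin{quote}
\proc{ExtendSeed}$(P,F,X)$\\
{\bf Input:} $P$ and $F$ as above, and a seed $X$ of sign $\sigma$. Let $Q=\fil(X)$.\\
{\bf Output:} a connected set $\hat X\supseteq Q$ such that
{\it (i)} $\hat X\setminus Q$ is disjoint from $F$ and forced to $\sigma$, and
{\it (ii)} for every solid $D\supseteq\hat X$ with $D\cap F\subseteq Q$, the set $D\setminus Q$ is clean and $f^\sigma(\fil(\hat X))\le f^\sigma(D)$.\\
{\bf Running Time:} $O(\log^2N)$.
\end{quote}

The \emph{extension} of $X$ is $X\cup(\hat X\setminus\fil(X))$. It is connected, because a path can enter $\fil(X)$ only at a cell of $X$. A \emph{block} of sign $\sigma$ is a component of the union of the extensions of the seeds of sign $\sigma$. Blocks are forced, and hence pairwise disjoint.

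The blocks split the problem. A \emph{region} is either $P$ itself or a hole of a block. The \emph{islands} of a region $C$ are the maximal sets among the fills of the blocks contained in $C$. Each island has the sign of its block. The other cells of $C$ are \emph{free} in $C$. The subproblem $P_C$ is obtained from $P[C]$ as follows.
\begin{enumerate}
\item If $C$ is a hole of a block, the ground takes the sign of that block. If $C=P$, it keeps its label.
\item In an island $R$ of sign $+$, the supply of a cell $v$ becomes the total capacity of the darts that leave $R$ from $v$. In an island $R$ of sign $-$, it becomes minus the total capacity of the darts that enter $R$ at $v$.
\item Every dart with both ends in the same island gets capacity $M$, the sum of the absolute values of all supplies after step 2.
\end{enumerate}

\begin{algorithm}[h]
\caption{\proc{Label}$(P,\Lambda)$}\label{alg:label}
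{\bf Input:} a complex $P$ with at most $N$ cells, $\beta(P)\le\beta_0$ and a labeled ground; a set $\Lambda$ of cells.\\
{\bf Output:} the restriction to $\Lambda$ of an optimal labeling.
\begin{algorithmic}[1]
\STATE $(F^+,F^-):=\proc{HitViolatedPatches}(P)$
\STATE if $F=\emptyset$, give all of $\Lambda$ the label of the ground and return
\STATE for all seeds $X$ in parallel, $\hat X:=\proc{ExtendSeed}(P,F,X)$
\STATE form the blocks, and give each cell of $\Lambda$ that lies in a block the sign of that block
\FOR{all regions $C$ in parallel}
\STATE let $\Lambda_C$ be the set of cells of $\Lambda$ that are free in $C$
\STATE if $\Lambda_C\ne\emptyset$, label it by \proc{Label}$(P_C,\Lambda_C)$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\paragraph{Correctness of Algorithm~\ref{alg:label}}
Appendix~\ref{apn:label} shows that the subproblems again have $\beta\le\beta_0$ and that their solutions combine into an optimal labeling. It also shows that the smallest violated solid set at least doubles in size from $P$ to $P_C$.

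\paragraph{Running Time Analysis}
At depth $d$ of the recursion, every violated solid set has at least $2^d$ cells. Once $2^d>N$, the instance is clean by Lemma~\ref{lem:simple}, so $F=\emptyset$ and the recursion stops. The sets $\Lambda$ of the calls at one depth are disjoint and nonempty, so there are at most $N$ such calls. Components, holes and fills are found by connectivity computations in $O(\log^2N)$ time. Each level thus takes $O(\log^3N)$ time, for a total of $O(\log^4N)$. The sum of all capacities and absolute supplies grows by a factor $O(N)$ per level, which adds $O(\log^2N)$ bits in all.

\section{Forcing a Cell in Every Violated Patch}\label{sec:hit}

We first describe \proc{HitViolatedPatches} in terms of abstract minimizations, and then show how to carry them out.

The basic step is Algorithm~\ref{alg:release}. It receives a violated patch $H$ with a run $K$ such that $H\setminus K$ is clean. The run plays the role of the separator in~\cite{BKMNW}: its unreleased cells act as part of the ground. At the first cell whose release creates a violation, all violated sets pass through that cell. The state before that moment depends only on how many cells have been released, so all positions can be examined at once.

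\begin{algorithm}[h]
\caption{\proc{ReleaseRun}$(H,K)$}\label{alg:release}
{\bf Input:} a violated patch $H$ and a run $K=p_1\cdots p_r$ of $H$ such that $H\setminus K$ is clean.\\
{\bf Output:} a sign $\tau$ and a connected $Y\subseteq H$ that meets $K$, with $f^\tau(Y)<f^\tau(Y')$ for all $Y'\subsetneq Y$.
\begin{algorithmic}[1]
\STATE let $W_i:=H\setminus\{p_{i+1},\dots,p_r\}$ for $0\le i\le r$
\STATE find the least $i$ for which $\min\{f^\tau(Y):p_i\in Y\subseteq W_i\}<0$ for some sign $\tau$
\RETURN $\tau$ and the smallest set $Y$ that attains this minimum
\end{algorithmic}
\end{algorithm}

Let $K$ be a subpath of a run of $P$. A patch is \emph{rooted at $K$} if one of its runs, the \emph{root}, is mapped onto $K$. Its \emph{branches} are the components that remain when the root is deleted. Among the connected patches that are rooted at $K$, avoid $F$ and have at most $N$ cells, we consider two classes:
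\begin{itemize}
\item $\mathcal T_s(K)$: those with $\beta=0$ whose branches have at most $s$ cells each;
\item $\mathcal C_j(K)$: those with $\beta\le j$ whose root lies on a cycle of the run graph.
\end{itemize}

\begin{algorithm}[h]
\caption{\proc{HitViolatedPatches}$(P)$}\label{alg:hit}
\begin{algorithmic}[1]
\STATE $F^+:=\emptyset$; $F^-:=\emptyset$; $h:=\lceil\log_2N\rceil$
\FOR{$\mathcal K=\mathcal T_0,\mathcal T_1,\mathcal T_3,\mathcal T_7,\dots,\mathcal T_{2^h-1},\ \mathcal C_1,\dots,\mathcal C_{\beta_0+1}$, in this order}
\FOR{all subpaths $K$ of runs of $P$ and both signs $\sigma$, in parallel}
\STATE find a patch $H\in\mathcal K(K)$ that minimizes $f^\sigma$
\STATE if $H$ exists and $f^\sigma(H)<0$, apply \proc{ReleaseRun} to $H$ and its root
\ENDFOR
\STATE for every pair $(\tau,Y)$ returned in this round, add the image of $Y$ in $P$ to $F^\tau$
\ENDFOR
\RETURN $(F^+,F^-)$
\end{algorithmic}
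\end{algorithm}

Both algorithms are proved correct in Appendix~\ref{apn:hit}.

\subsection{Finding a Cheapest Patch}

We use the theorem of Miller, Ramachandran and Kaltofen~\cite{MRK88}: a circuit of size $S$ and formal degree $\Delta$ over a commutative semiring can be evaluated in $O(\log S\,\log(S\Delta))$ time by $S^{O(1)}$ processors. Our semiring is $(\mathbb R\cup\{\infty\},\min,+)$. An input has degree one, a minimum takes the largest degree of its arguments, and a sum adds their degrees.

\begin{lemma}\label{lem:search}
Let $P$ be a complex with at most $N$ cells, and let $j$ be a constant. In $O(\log^2N)$ time, $N^{O(j+1)}$ processors can find a patch that minimizes $f^\sigma$ in any of the following classes, or report that the class is empty:
(a) $\mathcal T_s(K)$;
(b) $\mathcal C_j(K)$;
(c) the $Q$-patches with at most $N$ cells and $\beta\le j$ whose image lies in a given set $Q\cup A$.
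\end{lemma}

\begin{proof}
We first optimize over all connected patches with at most $N$ cells and $\beta\le j$ that are rooted at $K$ and whose other runs lie over a given set of \emph{allowed} cells. For a port $I$, let $w(I)$ be the total capacity of its darts and their reverses. By~\eqref{eq:marginal}, $f^+(H)$ is the sum of $f^+(R)$ over the runs $R$ of $H$, minus $w(I)$ for one port $I$ of each seam.

A spanning tree of the run graph omits at most $j$ seams. We try all lists of images of these seams in parallel. A list gives an indexed family $J_0$ of at most $2j$ ports of $P$, which we call \emph{stubs}. It remains to find a tree of runs in which each stub has a copy made of loose darts, these copies being disjoint. Any such tree becomes a patch when the stubs are joined in pairs, and joining them changes $f^+$ by an amount that depends only on the list.

Let $I$ be a possibly empty port of $P$, let $0\le m\le N$, and let $J\subseteq J_0$. Let $U(I,m,J)$ be the least contribution to $f^+$ of trees of runs attached along disjoint subports of $I$. The trees must have $m$ cells in total, and the stubs of $J$ must be placed on them or on unused darts of $I$. Let $B(I,m,J)$ be the same quantity for a single tree attached along all of $I$.

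For empty $I$, the value of $U$ is $0$ if $m=0$ and $J=\emptyset$, and is $\infty$ otherwise. For nonempty $I$, the first dart is unused, begins a stub, or begins a seam. Hence $U(I,m,J)$ is the minimum of
\[
\begin{array}{ll}
U(I\text{ without its first dart},m,J), &\\
U(I\setminus I',m,J\setminus\{I'\}) & \text{over stubs $I'\in J$ that are prefixes of $I$},\\
B(I',m',J')+U(I\setminus I',m-m',J\setminus J') & \text{over nonempty prefixes $I'$, $1\le m'\le m$, $J'\subseteq J$}.
\end{array}
\]
The value $B(I,m,J)$ is $\infty$ unless $I$ lies in one seam of $P$, in which case
\[
B(I,m,J)=\min\Big\{f^+(R)-w(I)+\sum_{i=1}^3U(I_i,m_i,J_i)\Big\}.
\]
Here $R$ ranges over the allowed subpaths of a run that contain the heads of $I$. The ports $I_1,I_2,I_3$ are what remains of the up and down darts of $R$ when the reverses of $I$ are removed. The $m_i$ sum to $m-|R|$, and the $J_i$ partition $J$. Since a patch may overlap itself, different subtrees impose no constraints on one another, and the recurrences are exact.

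The optimum is $f^+(K)$ plus two values of $U$, for the up and the down darts of $K$, minimized over the ways to divide the stubs and at most $N-|K|$ cells between them. For (a) and (b), the root uses its own copy of the table $U$. In (a) there are no stubs, and this copy permits only $m'\le s$. In (b) the list is nonempty, and this copy never puts the first stub into $J'$. This is correct because the root lies on a cycle exactly when some spanning tree omits a seam at the root.

For (c), fix $q\in Q$, try every root $K$ with $q\in K\subseteq Q\cup A$, and allow the cells of $(Q\cup A)\setminus\{q\}$. Let $\Gamma$ be the sum of all capacities and absolute supplies, and raise the capacities of the darts inside $Q$ to $2N\Gamma+1$. If no copy of a raised dart is loose, adjacent cells of $Q$ have equally many copies. The patch is then a $Q$-patch, and its value is unchanged and at most $N\Gamma$. Every other patch has value greater than $N\Gamma$.

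The recurrences form an acyclic circuit of size $N^{O(j+1)}$. By induction, $B(I,m,J)$ has degree at most $4m$ and $U(I,m,J)$ has degree at most $4m+1$. So all entries are evaluated in $O(\log^2N)$ time. Every finite entry then selects an alternative that attains its value. The resulting derivation trees have size $O(N)$, and $O(\log N)$ rounds of doubling their known depth unfold them into patches.
\end{proof}

\subsection{Minimizing over the Supersets of a Connected Set}

The same dynamic program minimizes over ordinary sets, provided that nothing is gained by covering a cell twice. The proof uses three general lemmas from the beginning of Appendix~\ref{apn:label}.

Let $H$ be a complex with at most $N$ cells, let $Q$ be a nonempty connected set of its cells, and let $A$ be disjoint from $Q$. Let $\mu^\sigma(Q,A)$ be the optimum in Lemma~\ref{lem:search}(c) for patches over $H$, with $j=\beta(H)+1$.

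\begin{lemma}\label{lem:exact}
Suppose that $A$ is clean and $Q\cup A$ has at most one hole. Then
\[
\mu^\sigma(Q,A)=\min\{f^\sigma(Y):Q\subseteq Y\subseteq Q\cup A\}.
\]
There is a unique smallest minimizer, and it is connected. If $Q\cup A$ has no holes, the smallest minimizer is $Q\cup\{v\in A:\mu^\sigma(Q,A\setminus\{v\})>\mu^\sigma(Q,A)\}$.
\end{lemma}

\begin{proof}
Consider a patch in the class, and let $Z_i$ be the set of cells with at least $i$ copies. For $i\ge2$ we have $Z_i\subseteq A$, so $f^+(Z_i)\ge0$. By Lemma~\ref{lem:levels} with $T=\emptyset$, the value of the patch is at least $f^+(Z_1)$. Hence $\mu^+$ is at least the stated minimum.

Conversely, take a minimizer $Y$ with the fewest leaving darts. Dropping a component disjoint from $Q$ does not increase $f^+$. By~\eqref{eq:hole}, neither does adding a hole that is contained in $A$. Both operations reduce the number of leaving darts. So $Y$ is connected, and each of its holes contains a cell outside $Q\cup A$, and therefore a hole of $Q\cup A$. By Lemma~\ref{lem:rank}, $\beta(H[Y])\le\beta(H)+1$, so $H[Y]$ belongs to the class.

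By submodularity, minimizers are closed under intersection. The smallest one is connected, since other components could be dropped. A cell $v\in A$ belongs to it exactly when forbidding $v$ increases the minimum. If $Q\cup A$ has no holes, removing $v$ creates at most one, and the first claim applies to $A\setminus\{v\}$.
\end{proof}

To implement \proc{ReleaseRun}, compute $\mu^\tau(\{p_i\},W_{i-1})$ for all $i$ and $\tau$ in parallel. No $W_i$ has a hole, because its complement is empty or is a path that ends at $p_r$, which has a loose dart. Let $i^*$ be the least index for which $W_{i^*}$ is not clean. By Lemma~\ref{lem:exact}, the computed values are the true minima for $i\le i^*$. So the first negative value occurs at $i^*$, and the same lemma yields the smallest minimizer.

\paragraph{Running Time Analysis}
Every patch passed to \proc{ReleaseRun} has at most $N$ cells and $\beta\le\beta_0+1$. A round of Algorithm~\ref{alg:hit} therefore consists of three parallel batches of calls to Lemma~\ref{lem:search}, with $j\le\beta_0+2$. There are $O(\log N)$ rounds, so the procedure takes $O(\log^3N)$ time.

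\section{Extending a Seed}\label{sec:extend}

The procedure \proc{ExtendSeed} looks for the best enlargement of a seed that involves no other seed. A cheapest patch may overlap itself, for example by winding around another seed. This does no harm. Its image is still forced, and we need the image to be optimal only when it surrounds no new seed.

\begin{algorithm}[h]
\caption{\proc{ExtendSeed}$(P,F,X)$}\label{alg:extend}
\begin{algorithmic}[1]
\STATE let $\sigma$ be the sign of $X$, and let $Q:=\fil(X)$
\STATE find $H$ minimizing $f^\sigma$ among the $Q$-patches with at most $N$ cells and $\beta\le\beta_0$ that avoid $F\setminus Q$\label{line:best}
\STATE find the smallest $Y$ minimizing $f^\sigma(Y)$ subject to $Q\subseteq Y\subseteq H$\label{line:trim}
\RETURN the image $\hat X$ of $Y$ in $P$
\end{algorithmic}
\end{algorithm}

Appendix~\ref{apn:extend} proves the procedure correct, and shows in particular that $H\setminus Q$ is clean. Line~\ref{line:best} is an instance of Lemma~\ref{lem:search}(c), and line~\ref{line:trim} is an instance of Lemma~\ref{lem:exact} with $A=H\setminus Q$. The running time is $O(\log^2N)$.

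\begin{thebibliography}{99}\small
\bibitem{AKM93} E.~Arkin, S.~Khuller, J.~Mitchell. Geometric knapsack problems. \emph{Algorithmica} 10, 1993.
\bibitem{BCFLR25} T.~Biedl, \'E.~Colin de Verdi\`ere, F.~Frati, A.~Lubiw, G.~Rote. Finding a shortest curve that separates few objects from many. \emph{SoCG}, 2025.
\bibitem{BKMNW} G.~Borradaile, P.~Klein, S.~Mozes, Y.~Nussbaum, C.~Wulff-Nilsen. Multiple-source multiple-sink maximum flow in directed planar graphs in near-linear time. \emph{FOCS}, 2011. arXiv:1105.2228.
\bibitem{CEN12} E.~Chambers, J.~Erickson, A.~Nayyeri. Homology flows, cohomology cuts. \emph{SIAM J. Comput.} 41, 2012.
\bibitem{CGGRT26} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, T.~Thierauf. Bipartite matching is in NC. Preprint, 2026. See also S.~Kopparty and S.~Saraf, arXiv:2607.15554.
\bibitem{DG22} S.~Datta, C.~Gupta. Evaluating monotone circuits on surfaces. ECCC TR22-147, 2022.
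\bibitem{DK95} A.~Delcher, S.~R. Kosaraju. An NC algorithm for evaluating monotone planar circuits. \emph{SIAM J. Comput.} 24, 1995.
\bibitem{Edmonds70} J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and Their Applications}, 1970.
\bibitem{EK14} M.~Elberfeld, K.~Kawarabayashi. Embedding and canonizing graphs of bounded genus in logspace. \emph{STOC}, 2014.
\bibitem{Eppstein03} D.~Eppstein. Dynamic generators of topologically embedded graphs. \emph{SODA}, 2003.
\bibitem{Gale57} D.~Gale. A theorem on flows in networks. \emph{Pacific J. Math.} 7, 1957.
\bibitem{GSS82} L.~Goldschlager, R.~Shaw, J.~Staples. The maximum flow problem is log space complete for P. \emph{Theoret. Comput. Sci.} 21, 1982.
\bibitem{GPS89} D.~Greig, B.~Porteous, A.~Seheult. Exact maximum a posteriori estimation for binary images. \emph{J. Roy. Statist. Soc. B} 51, 1989.
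\bibitem{Johnson87} D.~B. Johnson. Parallel algorithms for minimum cuts and maximum flows in planar networks. \emph{J. ACM} 34, 1987.
\bibitem{JV82} D.~B. Johnson, S.~Venkatesan. Using divide and conquer to find flows in directed planar networks in $O(n^{3/2}\log n)$ time. \emph{Allerton Conference}, 1982.
\bibitem{KP26} A.~Karczmarz, P.~Pilarski. Strongly polynomial parallel maximum flow revisited. arXiv:2608.12171, 2026.
\bibitem{KS21} A.~Karczmarz, P.~Sankowski. A deterministic parallel APSP algorithm and its applications. \emph{SODA}, 2021.
\bibitem{KUW86} R.~Karp, E.~Upfal, A.~Wigderson. Constructing a perfect matching is in random NC. \emph{Combinatorica} 6, 1986.
\bibitem{KPS25} S.~Khanna, A.~Putterman, J.~Song. Optimal parallel basis finding in graphic and related matroids. Preprint, 2025.
\bibitem{KM11} P.~Klein, S.~Mozes. Multiple-source single-sink maximum flow in directed planar graphs in $O(\text{diameter}\cdot n\log n)$ time. arXiv:1104.4728, 2011.
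\bibitem{Kovtun03} I.~Kovtun. Partial optimal labeling search for a NP-hard subclass of (max,+) problems. \emph{DAGM Symposium}, 2003.
\bibitem{LMS09} N.~Limaye, M.~Mahajan, J.~Sarma. Upper bounds for monotone planar circuit value and variants. \emph{Comput. Complexity} 18, 2009.
\bibitem{MN95} G.~Miller, J.~Naor. Flow in planar graphs with multiple sources and sinks. \emph{SIAM J. Comput.} 24, 1995.
\bibitem{MRK88} G.~Miller, V.~Ramachandran, E.~Kaltofen. Efficient parallel evaluation of straight-line code and arithmetic circuits. \emph{SIAM J. Comput.} 17, 1988.
\bibitem{Orlin93} J.~Orlin. A faster strongly polynomial minimum cost flow algorithm. \emph{Oper. Res.} 41, 1993.
\bibitem{OS93} J.~Orlin, C.~Stein. Parallel algorithms for the assignment and minimum-cost flow problems. \emph{Oper. Res. Lett.} 14, 1993.
\bibitem{Sankowski18} P.~Sankowski. NC algorithms for weighted planar perfect matching and related problems. \emph{ICALP}, 2018. arXiv:1709.07869.
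\bibitem{VSBR83} L.~Valiant, S.~Skyum, S.~Berkowitz, C.~Rackoff. Fast parallel computation of polynomials using few processors. \emph{SIAM J. Comput.} 12, 1983.
\bibitem{Yang91} H.~Yang. An NC algorithm for the general planar monotone circuit value problem. \emph{IEEE Symposium on Parallel and Distributed Processing}, 1991.
\end{thebibliography}

\appendix

\section{Correctness of Algorithm~\ref{alg:label}}\label{apn:label}

The first five lemmas of this appendix hold in every complex $P$, and depend only on Section~\ref{sec:prel}.

\begin{lemma}\label{lem:fill}
(a) If $X$ is nonempty and connected, then $\fil(X)$ and every hole of $X$ are solid.
(b) If $X\subseteq D$ and $D$ has no holes, then $\fil(X)\subseteq D$.
(c) If two connected sets are disjoint, then their fills are disjoint, or the fill of one lies in a hole of the other.
(d) If $C$ is solid, then every solid set of $P[C]$ is solid in $P$.
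\end{lemma}

\begin{proof}
A set has no holes exactly when every cell outside it has a path to the ground that avoids it. This gives (b) and (d). It also gives the claim about $\fil(X)$, since every hole is adjacent to $X$. Let $Z$ be a hole of $X$. A path to the ground from outside $Z$ can enter and leave $Z$ only through $X$, so it can be rerouted inside $X$ to avoid $Z$. This completes (a).

For (c), let the sets be $X$ and $X'$. If $X'$ lies in a hole of $X$, then so does $\fil(X')$, by (a) and (b). Otherwise $X'$ is disjoint from the connected set $\fil(X)$. Then $\fil(X)$ lies in one component of $P\setminus X'$, which is a hole of $X'$ or is disjoint from $\fil(X')$.
\end{proof}

\begin{lemma}[rank lemma]\label{lem:rank}
If $X$ has $h$ holes, then $\beta(P[X])\le\beta(P)+h$.
\end{lemma}

\begin{proof}
A \emph{square} is the $4$-cycle through two consecutive edges of a seam. Let $\mathcal Z(P)$ be the cycle space over $\mathbb Z_2$ of the graph on the cells, and let $\mathcal S(P)$ be the span of the squares. The squares are linearly independent, because a nonempty set of squares of one seam covers some edge of that seam exactly once. A seam of $\ell$ edges has $\ell-1$ squares, and a run of $\ell$ cells has $\ell-1$ edges. Counting edges gives $\beta(P)=\dim\mathcal Z(P)/\mathcal S(P)$. The squares of $P[X]$ are the squares of $P$ with all four cells in $X$. It therefore suffices to show that $\mathcal S(P[X])$ has codimension at most $h$ in $\mathcal Z(P[X])\cap\mathcal S(P)$.

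Let $z$ belong to this intersection. It is the sum of a unique set $\Sigma$ of squares. A \emph{corner} of a cell is a pair of one horizontal and one vertical dart of the cell. Each corner lies in at most one square. For $v\notin X$, no edge at $v$ belongs to $z$. So two corners of $v$ that share a dart are both covered by $\Sigma$ or both uncovered, and they are uncovered if the dart is loose. Hence $v$ has all four corners covered or none. This status is the same for adjacent cells outside $X$, and so is constant on each component of $P\setminus X$. Only holes can be covered. The linear map that sends $z$ to the set of covered holes has rank at most $h$, and its kernel is $\mathcal S(P[X])$.
\end{proof}

In particular, solid sets have $\beta\le\beta(P)$. Thus every subproblem $P_C$ is a valid input to \proc{Label}.

\begin{lemma}\label{lem:simple}
If $W$ has $h$ holes and is not clean, then $W$ has a connected violated subset $Y$ with at most $h$ holes. In particular, $\beta(P[Y])\le\beta(P)+h$.
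\end{lemma}

\begin{proof}
Every nonempty set has a leaving dart. Choose a violated $Y\subseteq W$ with the fewest leaving darts. It is connected, since otherwise one of its components would be a better choice. Suppose that a hole $Z$ of $Y$ lies in $W$. By~\eqref{eq:hole}, one of $Z$ and $Y\cup Z$ is violated. Their numbers of leaving darts add up to that of $Y$, a contradiction. So each hole of $Y$ contains a component of $P\setminus W$, and that component is a hole of $W$.
\end{proof}

\begin{lemma}[levels lemma]\label{lem:levels}
Let $H$ be a patch over $P$, let $T\subseteq P$, and let $H_T$ be the set of copies of cells of $T$. Let $Z_i$ be the set of cells outside $T$ that have at least $i$ copies. Then
\[
f^+(H)-f^+(H_T)\ \ge\ \sum_{i\ge1}\big(f^+(T\cup Z_i)-f^+(T)\big).
\]
\end{lemma}

\begin{proof}
Let $\alpha(u)$ be the number of copies of $u$, with $\alpha=0$ at the ground. Expand both sides by~\eqref{eq:marginal}. A cell $u\notin T$ contributes $-\alpha(u)b(u)$ to each side. Consider a dart $d$ from $u$ to $v$, with reverse $\bar d$.

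If $v\in T$, the edge contributes $-\alpha(u)c(\bar d)$ to the right side. On the left, each copy of $d$ contributes $-c(\bar d)$ if it leads to a cell and $c(d)$ if it is loose.

If $v\notin T$, the dart contributes $\max\{\alpha(u)-\alpha(v),0\}\,c(d)$ to the right side. On the left, each loose copy contributes $c(d)$ and the others contribute nothing. At most $\alpha(v)$ copies are not loose.
\end{proof}

\begin{lemma}[forcing lemma]\label{lem:force}
Let $H$ be a $Q$-patch, or any patch with $Q=\emptyset$, and let $X$ be its image. Suppose that $f^+(H)<f^+(Y)$ whenever $Q\subseteq Y\subsetneq H$. Then $f^+(X)<f^+(T)$ whenever $Q\subseteq T\subsetneq X$. If, moreover, every cell of $Q$ adjacent to $X\setminus Q$ is forced to $+$, then so is every cell of $X\setminus Q$.
\end{lemma}

\begin{proof}
Let $T$ be any minimizer of $f^+$ subject to $Q\subseteq T\subseteq X$. Lemma~\ref{lem:levels} gives $f^+(H)\ge f^+(H_T)$. Hence $H_T=H$ and $T=X$, which proves the first claim.

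Let $S$ be the set of nodes labeled $+$ in an optimal labeling, possibly including the ground. Suppose that $Z=X\setminus(Q\cup S)$ is nonempty, and put $T=X\setminus Z$. All neighbors of $Z$ in $T$ belong to $S$. Giving $Z$ the label $+$ changes the cost by
\[
f^+(Z)-w(S,Z)\le f^+(Z)-w(T,Z)=f^+(X)-f^+(T)<0,
\]
a contradiction.
\end{proof}

The next two lemmas assume the output guarantees stated in Section~\ref{sec:algo}, which are proved in Appendices~\ref{apn:hit} and~\ref{apn:extend}.

\begin{lemma}\label{lem:double}
If every violated solid set of $P$ has at least $a$ cells, then every violated solid set of a subproblem $P_C$ has at least $2a$ cells.
\end{lemma}

\begin{proof}
The fill of a seed has no holes and is not clean. By Lemma~\ref{lem:simple} it contains a violated solid set, so it has at least $a$ cells. Every block contains a seed, so every island has at least $a$ cells as well. The islands of $C$ are disjoint by Lemma~\ref{lem:fill}(c). A block that meets $C$ is contained in $C$, together with its fill, so free cells lie in no block.

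Let $D$ be a solid set of $P_C$ with fewer than $2a$ cells. It is solid in $P$ by Lemma~\ref{lem:fill}(d). Write $\tilde f^\sigma$ for values in $P_C$. We show that $\tilde f^+(D)$ and $\tilde f^-(D)$ are non-negative.

If $D$ contains part but not all of an island, then a dart of capacity $M$ leaves $D$ and another enters it, and the claim holds. If $D$ meets no island, then $\tilde f^\sigma(D)=f^\sigma(D)$. The patch $P[D]$ is connected, avoids $F$ and has $\beta\le\beta_0$, so it is not violated. In the remaining case, $D$ consists of free cells and exactly one island $R=\fil(Y)$. We may assume that the block $Y$ has sign $+$.

A seed that meets $D$ lies in $Y$ or in a hole of $Y$, so its fill lies in $R$. Since $|D|<2a$, no two of these fills are disjoint. Let $X$ be the seed meeting $D$ whose fill $Q$ is largest. By Lemma~\ref{lem:fill}(c), the others lie in holes of $X$. Hence $D\cap F\subseteq Q$. Also $X\subseteq Y$: otherwise $Q$ would lie in a hole of $Y$, although $Y$ contains a seed and that seed lies in $Q$.

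We claim that $R=\fil(\hat X)$. The extension of $X$ lies in $Y$, and $Q\subseteq R$, so $\hat X\subseteq R$. The extension of any other seed in $Y$ is connected, is disjoint from $X$ and meets a hole of $X$, so it lies in $Q$. Hence $Y\subseteq\hat X$, and the claim follows from Lemma~\ref{lem:fill}(b).

The supply of $R$ in $P_C$ is $\out(R)$. By guarantee {\it (ii)} of \proc{ExtendSeed},
\[
\tilde f^+(D)=\out(D)-b(D\setminus R)-\out(R)=f^+(D)-f^+(R)\ge0.
\]
A dart that enters $D\setminus R$ either enters $D$ or leaves $R$. Since $D\setminus Q$ is clean,
\[
\tilde f^-(D)=\inn(D)+b(D\setminus R)+\out(R)\ge f^-(D\setminus R)\ge0.\qedhere
\]
\end{proof}

\begin{lemma}
Algorithm~\ref{alg:label} returns the restriction of an optimal labeling.
\end{lemma}

\begin{proof}
The recursion is finite by Lemma~\ref{lem:double}, so we use induction on it. If $F=\emptyset$, then $P$ is clean, by Lemma~\ref{lem:simple} and guarantee {\it (iii)} of \proc{HitViolatedPatches}. Giving a set $Z$ the label $\tau$ opposite to that of the ground changes the cost of the constant labeling by $f^\tau(Z)\ge0$. So the constant labeling is optimal.

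Otherwise, fix the labels of the blocks, which are forced. Let $v$ be a cell in no block. The fills of blocks that contain $v$ are nested. So $v$ is free in exactly one region $C$: a hole of the innermost such block, or $P$ if there is none. Every neighbor of $v$ is free in $C$, or lies in a block whose fill is an island of $C$, or is represented by the ground of $P_C$ and has its label. The cost is therefore a constant plus one term for each region. The term of $C$ is the cost in $P_C$ of the labels of the free cells, when each island is labeled with its sign.

In $P_C$, labeling a whole island $R$ with its sign never increases the cost. Indeed, if the sign is $+$ and $Z\subseteq R$ is the set of relabeled cells, then every newly cut dart leaves $R$ from $Z$. The total capacity of such darts is at most the supply of $Z$ in $P_C$. Hence the labels of the free cells in any optimal labeling of $P_C$ minimize the term of $C$. Together with the labels of the blocks, they form an optimal labeling of $P$.
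\end{proof}

\section{Correctness of Algorithms~\ref{alg:release} and~\ref{alg:hit}}\label{apn:hit}

\begin{lemma}\label{lem:release}
The output of Algorithm~\ref{alg:release} is as stated.
\end{lemma}

\begin{proof}
The set $W_0$ is clean and $W_r$ is not. The index $i$ found by the algorithm is the first for which $W_i$ is not clean. The set $Y$ contains $p_i$, and is connected by Lemma~\ref{lem:exact}. A proper subset that contains $p_i$ has a larger value, because $Y$ is the smallest minimizer. Any other subset lies in $W_{i-1}$, and so has value at least $0>f^\tau(Y)$.
\end{proof}

\begin{lemma}
Algorithm~\ref{alg:hit} meets the guarantees of Section~\ref{sec:algo}.
\end{lemma}

\begin{proof}
Call a patch \emph{bad} if it is connected and violated, has at most $N$ cells, and avoids the current set $F$. We prove the following by induction.
\begin{enumerate}
\item Before round $\mathcal T_s$, no bad patch has $\beta=0$ and at most $s$ cells.
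\item Before round $\mathcal C_j$, no bad patch has $\beta<j$.
\end{enumerate}
The first statement is trivial for $s=0$.

We first check that the calls to \proc{ReleaseRun} are valid. In round $\mathcal T_s$, every branch of $H$ has $\beta=0$ and at most $s$ cells. In round $\mathcal C_j$, every branch has $\beta<j$, since the root lies on a cycle. Suppose a branch is not clean. Lemma~\ref{lem:simple}, applied to the branch as a complex, gives a bad patch whose size and cycle rank are at most those of the branch. This contradicts the invariant. No edge joins two branches, so their union is clean.

By Lemmas~\ref{lem:release} and~\ref{lem:force}, each set added to $F^\tau$ is connected, violated, and forced to $\tau$. This proves {\it (i)} and {\it (ii)}.

Now let $H^*$ be a patch that is bad at the start of round $\mathcal T_s$, with $\beta=0$ and at most $2s+1$ cells. Weight each node of its run tree by its number of cells, take a centroid as the root, and let $K$ be its image. Then $H^*\in\mathcal T_s(K)$. Similarly, if $H^*$ is bad at the start of round $\mathcal C_j$ and has $\beta=j$, take a root on a cycle, so that $H^*\in\mathcal C_j(K)$.

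In both cases, for a suitable sign $\sigma$, the patch $H$ chosen for $K$ satisfies $f^\sigma(H)\le f^\sigma(H^*)<0$. So \proc{ReleaseRun} is called, and a cell of $K$ enters $F$. After the round, $H^*$ no longer avoids $F$. Since $F$ only grows, the invariant holds for the next round. After the last round it gives {\it (iii)}.
\end{proof}

\section{Correctness of Algorithm~\ref{alg:extend}}\label{apn:extend}

\begin{lemma}
In Algorithm~\ref{alg:extend}, the set $H\setminus Q$ is clean, and the output meets the guarantees of Section~\ref{sec:algo}.
\end{lemma}

\begin{proof}
Assume $\sigma=+$. The class in line~\ref{line:best} is nonempty, since it contains $P[Q]$. In $H$, the set $H\setminus Q$ has at most one hole. If it were not clean, Lemma~\ref{lem:simple} would give a violated connected patch with at most $N$ cells and $\beta\le\beta_0+1$ that avoids $F$. There is no such patch, so $H\setminus Q$ is clean.

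By Lemma~\ref{lem:exact}, $Y$ is connected, so $H[Y]$ is a $Q$-patch and $\hat X$ is connected. Since $Y$ is the smallest minimizer, Lemma~\ref{lem:force} applies to $H[Y]$. The cells of $Q$ with a neighbor outside $Q$ belong to $X$, and are forced to $+$. This proves {\it (i)}.

Let $D\supseteq\hat X$ be solid with $D\cap F\subseteq Q$. The set $D\setminus Q$ is disjoint from $F$, and its only possible hole is $Q$. So it is clean, by the argument used for $H\setminus Q$. Finally,
\[
f^+(\fil(\hat X))\le f^+(\hat X)\le f^+(Y)\le f^+(H)\le f^+(D).
\]
The first inequality follows from~\eqref{eq:hole}, because the holes of $\hat X$ lie in $D\setminus Q$. The second follows from Lemma~\ref{lem:levels} with $T=\emptyset$, because the cells with several copies in $Y$ lie in $D\setminus Q$. The third holds by the choice of $Y$. The fourth holds because $P[D]$ belongs to the class in line~\ref{line:best}, by Lemma~\ref{lem:rank}. This proves {\it (ii)}.
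\end{proof}

\section{Converting an Embedded Graph into a Complex}\label{apn:draw}

Elberfeld and Kawarabayashi~\cite{EK14} show that, for fixed $g$, logarithmic space suffices to decide whether a graph has Euler genus at most $g$ and to construct such an embedding. These tasks therefore take $O(\log^2n)$ parallel time. We merge parallel edges, discard loops, and treat components separately.

\begin{lemma}\label{lem:draw}
A labeling problem on a connected $n$-node graph $G$ of Euler genus at most $g$ reduces in $O(\log^2n)$ time to a labeling problem on a complex with $n^{O(1)}$ cells and $\beta\le3g$.
\end{lemma}

\begin{proof}
Take a cellular embedding of Euler genus $\gamma\le g$ and a spanning tree $T$. The duals of the non-tree edges form a connected graph of cycle rank $\gamma$, whose complement in the surface is an open disc. Its \emph{core} is its largest subgraph of minimum degree at least two. The core consists of the edges on cycles and the bridges with a cycle on each side, so it can be found by connectivity tests. If $\gamma=0$ the core is empty. Otherwise its complement is again a disc, and it consists of at most $3\gamma$ paths, possibly closed, whose inner nodes have degree two in the core. The edges of $G$ that cross one such path form a \emph{band}. The other non-tree edges are \emph{chords}.

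Walk around $T$ and list the ends of the non-tree edges. The boundary of the disc follows each core path twice. Hence, among the ends of band edges, those of one band form two intervals, matched in the same or in the opposite order. Start the walk at the beginning of such an interval, if there is one, and root $T$ there. Chords lie inside the disc (or on the sphere), so no two of them interleave, and no band end lies between the ends of a chord.

In the order of the walk, create a grid column for each end of a non-tree edge and for each visit to a node. Each column is owned by the corresponding node. Insert unused columns so that consecutive band ends are equally spaced. We assign to each node $v$ a connected set of cells, as follows.
\begin{itemize}
\item In row $\operatorname{depth}(v)$, the node $v$ gets the shortest interval that covers the columns of its subtree. It also gets the cells above this row, up to row $n$, in its own columns. Each tree edge is represented by a vertical edge between two such intervals.
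\item A chord with ends in columns $x<y$ is drawn above row $n$: up column $x$ to row $n+y-x$, across, and down column $y$. These cells go to the owner of $x$. The edge between rows $n$ and $n+1$ in column $y$ represents the chord.
\item The column of each band end is continued to the top row, which lies above all chords. The two intervals of a band span two equally long ports of up darts of the top row. Add a new run of this length, and join its two sides to these ports by seams, in the order that matches the ends. The new cell between the ends of a band edge goes to the owner of one end, and its edge to the other end represents the band edge.
\end{itemize}
The assigned sets are disjoint. The grid has $\beta=0$, and each band adds one run and two seams, so $\beta\le3g$.

Give each representing edge the capacities of the edge it represents, and put the supply $b(v)$ on one cell of $v$. Give the darts between cells of the same node the capacity $1+\sum_v|b(v)|$. All other capacities and supplies are zero. A labeling that splits the cells of a node has positive cost, whereas labeling every cell $-$ costs zero. Every other labeling has the same cost as the corresponding labeling of $G$.
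\end{proof}

Fixing the label of a node amounts to deleting the node, changing the supplies of its neighbors, and adding a constant to the cost. For a graph as in Theorem~\ref{thm:main}, we find a suitable set of at most $k$ nodes, the \emph{apices}, by trying all such sets. We then try all labelings of the apices in parallel. Thus any labeling problem on such a graph, with any set of prescribed labels, is solved in $O(\log^4n)$ time.

\section{Converting Minimum Cuts into a Maximum Flow}\label{apn:flow}

A \emph{$b$-flow} is an antisymmetric function on darts that is bounded above by $c$ and has net outflow $b(v)$ at each node $v$. Gale~\cite{Gale57} proved that one exists if and only if the supplies sum to zero and $f^+(S)\ge0$ for all $S$.

Add two more apices $s$ and $t$. Join $s$ to the sources, and the sinks to $t$, by arcs whose capacity exceeds the sum of all original capacities. An optimal labeling with zero supplies, with $s$ labeled $+$ and $t$ labeled $-$, is a minimum cut. Let $\nu$ be its cost. Put $b(s)=\nu$, $b(t)=-\nu$, and $b=0$ elsewhere. A $b$-flow exists, and any $b$-flow is a maximum flow.

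\paragraph{Removing an apex}
Let $z$ be an apex. Split it into leaves $z_1,\dots,z_d$ of supply zero, one for each incident edge. For a set $A$ of leaves, let $\rho(A)$ be the minimum of $f^+(S)$ over the sets $S$ whose leaves are exactly $A$. The function $\rho$ is submodular, since it is a partial minimum of a submodular function. Because a $b$-flow exists, $\rho(\emptyset)=0$ and $\rho(\{z_1,\dots,z_d\})=b(z)$. Put
\[
x_i=\rho(\{z_1,\dots,z_i\})-\rho(\{z_1,\dots,z_{i-1}\}).
\]
These numbers come from one parallel batch of labeling problems. They sum to $b(z)$, and by Edmonds' greedy theorem~\cite{Edmonds70} they satisfy $\sum_{z_i\in A}x_i\le\rho(A)$ for all $A$. These are Gale's conditions for supplies $x_i$ at the leaves. So some $b$-flow sends $x_i$ out of $z$ along the $i$th edge, for every $i$. Fix these values, add $x_i$ to the supply of the $i$th neighbor, and delete $z$. After at most $k+2$ such stages no apex remains.

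\paragraph{Routing on the surface}
This step follows Miller and Naor~\cite{MN95} and Chambers, Erickson and Nayyeri~\cite{CEN12}. Consider a component with $m$ edges and a cellular embedding of Euler genus $\gamma=O(1)$. We may assume that the surface is orientable. Otherwise we lift the instance to the orientable double cover, where it is still feasible, and average the resulting flow over the two copies of each dart.

Route the supplies along a spanning tree, ignoring capacities, to obtain a flow $h_0$. A tree--cotree decomposition~\cite{Eppstein03} gives unit circulations $h_1,\dots,h_\gamma$ along simple cycles that form a homology basis. Every flow with supplies $b$ equals $h_0+\sum_iy_ih_i$ plus differences of face potentials, for a unique vector $y$ that depends affinely on the flow. For a given $y$, potentials that respect the capacities exist exactly when the dual has no negative cycle under the lengths $c-h_0-\sum_iy_ih_i$. In that case, dual distances are such potentials.

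For $a\in\{-m,\dots,m\}^\gamma$, let $\ell_a$ be the least $(c-h_0)$-length of a closed dual walk of at most $m$ darts on which each $h_i$ sums to $a_i$. All $\ell_a$ are obtained by repeated $(\min,+)$ matrix multiplication, on pairs of a face and a vector of partial sums. The admissible vectors $y$ are those with $\langle a,y\rangle\le\ell_a$ for all $a$. They form a nonempty bounded polytope of constant dimension with polynomially many constraints. We find a vertex by trying every set of $\gamma$ constraints, and compute the dual distances for it. This takes $O(\log^2n)$ time, and completes the proof of Theorem~\ref{thm:main}.

\section{Evaluating Monotone Threshold Circuits}\label{apn:circuits}

As in~\cite{GSS82}, we let exponentially large weights enforce the order of evaluation. Number the gates $1,\dots,n$ in topological order. Gate $v$ outputs $1$ if and only if $\sum_uw_{uv}x_u\ge\theta_v$, where $x_u$ is the output of gate $u$, the weights are non-negative integers, and $\theta_v$ is an integer. An input is a gate without predecessors. For $x\in\{0,1\}^n$ put
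\[
e_v(x)=x_v\Big(2\theta_v-1-2\sum_uw_{uv}x_u\Big),\qquad
E(x)=\sum_v(2B+1)^{n-v}e_v(x),
\]
where $B=1+2\sum_v|\theta_v|+2\sum_{u,v}w_{uv}$, so that $|e_v|\le B$.

Let $x$ differ from the true values of the gates, first at gate $v$. Compared with the true values, the terms before $v$ are unchanged and the term of $v$ is larger by at least $(2B+1)^{n-v}$. The later terms are smaller by at most $2B\sum_{u>v}(2B+1)^{n-u}=(2B+1)^{n-v}-1$ in total. So the true values are the unique minimizer of $E$.

Since $-x_vx_u=x_v(1-x_u)-x_v$, the function $E$ is the cost function of a labeling problem on the graph of the circuit, in which $x_v=1$ stands for the label $+$. Its capacities and supplies have polynomially many bits. By Appendix~\ref{apn:draw}, the circuit can be evaluated in NC whenever its graph is as in Theorem~\ref{thm:main}.

\end{document}
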